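\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\BD}{\mathbf{D}}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\HC}{\mathsf{C}}
\newcommand{\NHH}{\mathsf{NHH}}
\newcommand{\opp}{\mathsf{opp}}
\DeclareMathOperator{\Perf}{\mathsf{Perf}}
\DeclareMathOperator{\RHom}{\mathsf{RHom}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Ker}{\mathsf{Ker}}
\DeclareMathOperator{\Def}{\mathsf{Def}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

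\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Rigid phantom categories]{Rigid phantom categories\\and a fake noncommutative point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that phantom categories can be rigid. For every $N$ we construct a phantom in the derived category
of a smooth projective rational variety whose Hochschild cohomology in degrees up to $N$ is spanned by the unit.
It follows that in characteristic zero the formal deformation space of any smooth and proper DG-category,
and its Hochschild cohomology up to any fixed degree, are those of a phantom. The examples lie in tensor powers of a
fake point: a smooth and proper category which has the additive invariants and the Hochschild cohomology of the base field
but is not Morita equivalent to it. We also show that the restriction to a bounded range of degrees is necessary.
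\end{abstract}

\maketitle

\section{Introduction}

Let $\CP$ be a phantom, that is, a nonzero smooth and proper DG-category whose Grothendieck group and Hochschild homology vanish.
Its Hochschild cohomology is never zero, and it governs the deformations of $\CP$.
In this paper we determine which formal deformation spaces a phantom can have, and which Hochschild cohomology it can have up to
any given degree. In particular, we decide whether a phantom can be rigid.

The first phantoms were found on determinantal Barlow surfaces by B\"ohning--Graf von Bothmer--Katzarkov--Sosna~\cite{BBKS}
and on products of surfaces by Gorchinskiy--Orlov~\cite{GO}. They were followed by the examples of Cho--Lee on Dolgachev surfaces~\cite{CL},
of Krah on the blowup of the plane in ten points~\cite{Kr}, of Ma--Xiong--Yang and He--Liu--Sheng--Zhou on other rational
surfaces~\cite{MXY,HLSZ}, and of Liu--Shen on quivers with three vertices~\cite{LS}.

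The main tool for computing their Hochschild cohomology is Kuznetsov's height of an exceptional collection~\cite{Ku}.
If a collection on a variety $X$ has height at least $3$, then $H^1(X,T_X)$ embeds into the second Hochschild cohomology of
the orthogonal complement. All the surfaces above have moduli, so computations of this kind produce phantoms which deform.
The basic example of Liu and Shen also has $\HH^2 \ne 0$. The closest known approximation to a rigid phantom seems to be the
Galkin--Shinder category on the Beauville surface~\cite{GS}. It has $\HH^1 = \HH^2 = 0$ and $\HH^3 \ne 0$ by~\cite{Ku},
but its Grothendieck group is a nonzero finite group. One is thus led to ask whether a phantom must carry deformations or obstructions,
and more generally whether being a phantom restricts the deformation theory in any way. We have not seen this stated as a conjecture,
and we know of no rigid phantom in the literature.

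We show that there is no restriction. Over any field $\kk$ of characteristic zero we construct
phantoms $\CP_1,\CP_2,\dots$, each admissible in the derived category of a smooth projective rational variety, with
\begin{equation*}
\HH^0(\CP_n) = \kk
\qquad\text{and}\qquad
\HH^t(\CP_n) = 0 \quad\text{for all $t \le 2n-2$, $t \ne 0$}
\end{equation*}
(Theorem~\ref{main}). Thus $\CP_2$ is rigid and has no infinitesimal automorphisms, and for $\CP_3$ the obstruction space vanishes as well.
Taking tensor products, we find for every nonzero smooth and proper DG-category $\CA$ and every $N$ a phantom $\CP$ with
\begin{equation*}
\HH^t(\CP) \cong \HH^t(\CA) \quad\text{for $t \le N$},
\qquad
\Def_\CP \cong \Def_\CA.
\end{equation*}
The first isomorphism respects products and brackets, and the second is an isomorphism of formal deformation spaces, with no
additional smooth factor (Theorem~\ref{universal}).

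The construction rests on one auxiliary category. We find a smooth and proper category $\CC$ with a semiorthogonal decomposition
\begin{equation*}
\CC = \langle \CP_1, E \rangle,
\qquad
\HH^\bullet(\CC) = \kk,
\end{equation*}
where $E$ is an exceptional object and $\CP_1$ is a phantom (Theorem~\ref{fake}). Neither additive invariants nor Hochschild cohomology
distinguish $\CC$ from the derived category of a point, so we call it a {\em fake point}. The height of an exceptional object
is additive under tensor products, and $\CP_n$ is the orthogonal of $E^{\boxtimes n}$ in $\CC^{\otimes n}$.

To build $\CC$ we start from the phantom of Liu and Shen and embed it into the derived category of an algebra whose Hochschild
cohomology is $\kk$. The quiver of this algebra is a tree, and the coefficients of the original relations are recorded by incidences
of points and hyperplanes. This way of encoding equations goes back to von Staudt and underlies Mn\"ev's universality theorem~\cite{Mn}.
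The idea of turning a presentation of a smooth and proper category into an embedding in a category with a full exceptional
collection is due to Efimov~\cite{Ef}.

We end by observing that the Euler characteristic of the Hochschild cohomology of a universal phantom is zero.
So the classes of positive degree can be moved arbitrarily far up, but they cannot all be removed.

\section{Preliminaries}

Throughout the paper $\kk$ is a field of characteristic zero, and modules are left modules.

\subsection{Saturated categories}

A DG-category is called {\sf saturated} if it is equivalent to the category $\Perf(B)$ of perfect modules over a smooth and proper
DG-algebra $B$. We put $\Perf(B) \otimes \Perf(B') = \Perf(B \otimes B')$ and write $\boxtimes$ for the external product of objects.
We use the following standard facts, for which we refer to~\cite{LuS,Or}. Tensor products, opposites and admissible subcategories
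of saturated categories are saturated. A fully faithful DG-functor between saturated categories has admissible image.
A module over a smooth and proper $B$ is perfect if and only if its total cohomology is finite dimensional.
The category $\Perf(B)$ has a Serre functor $S$, given by the tensor product with the linear dual of $B$. In particular,
\begin{equation}\label{serre}
S(E \boxtimes E') \cong S(E) \boxtimes S(E').
\end{equation}

Let $\CQ$ be saturated and $G \in \CQ$. The {\sf one-point extension} $\CQ[G]$ is the gluing of $\CQ$ and $\Perf(\kk)$ along the module represented by $G$.
It is a saturated category with a semiorthogonal decomposition $\langle \CQ, E\rangle$, where $E$ is exceptional and
\begin{equation*}
\RHom(E,F) = 0,
\qquad
\RHom(F,E) = \RHom(F,G)
\qquad\text{for $F \in \CQ$}.
\end{equation*}

We will also need Orlov's realization theorem \cite[Theorem~5.8]{Or}: a proper DG-category with a full exceptional collection
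embeds fully faithfully into $\BD^b(Y)$ for some iterated projective bundle $Y$ over $\kk$.

\subsection{Hochschild cohomology}

We denote the Hochschild cochain complex by $\HC^\bullet$ and its cohomology by $\HH^\bullet$. Both are Morita invariant.
The unit in $\HH^0(\CD)$ is nonzero whenever $\CD \ne 0$, because it evaluates to the identity on every object.
For a one-point extension there is a distinguished triangle
\begin{equation}\label{happel}
\HC^\bullet(\CQ[G]) \to \HC^\bullet(\CQ) \oplus \kk \to \RHom(G,G).
\end{equation}
The first arrow consists of the restrictions to the two components, which preserve units. The second is the difference of the
evaluation at $G$ and the unit map. This is Happel's sequence~\cite{Ha}, in the DG form given by Keller~\cite{Ke}.

\begin{lemma}\label{kunneth}
Let $B$ and $B'$ be smooth DG-algebras. Then $\HH^\bullet(B \otimes B') \cong \HH^\bullet(B) \otimes \HH^\bullet(B')$.
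The map $\xi \mapsto \xi \otimes 1$ is induced by a morphism $\HC^\bullet(B) \to \HC^\bullet(B\otimes B')$
which preserves the cup product and the Gerstenhaber bracket.
\end{lemma}
\begin{proof}
The first claim is the K\"unneth formula for the diagonal bimodules, which are perfect. For the second, send a cochain $\varphi$
with $p$ arguments to the cochain
\begin{equation*}
(b_1 \otimes b'_1,\dots,b_p\otimes b'_p) \mapsto \pm\, \varphi(b_1,\dots,b_p) \otimes b'_1 \cdots b'_p,
\end{equation*}
with the Koszul sign. This map commutes with the internal differentials and takes the multiplication to the multiplication.
Since $B'$ is associative and unital, it commutes with the insertion of one cochain into another. Hence it preserves the Hochschild
differential, the product and the bracket. Finally, the new cochain is the composition of $\varphi \otimes \mathrm{id}_{B'}$ with the
quasiisomorphism $\mathrm{Bar}(B \otimes B') \to \mathrm{Bar}(B) \otimes B'$ which multiplies all the factors from $B'$.
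So for a cocycle $\varphi$ it represents $[\varphi] \otimes 1$.
\end{proof}

The {\sf formal deformation space} $\Def_\CD$ is the functor on local Artin $\kk$-algebras with residue field $\kk$ given by the Maurer--Cartan elements of
the DG Lie algebra $\HC^\bullet(\CD)[1]$ modulo gauge equivalence. Its tangent space is $\HH^2(\CD)$, and the obstructions lie in $\HH^3(\CD)$.
We call $\CD$ {\sf rigid} if $\HH^2(\CD) = 0$.

\subsection{Phantoms}

We use additive invariants in the sense of Tabuada~\cite{Ta}; examples are $K$-theory and Hochschild homology.
They take semiorthogonal decompositions to direct sums. All of them factor through a universal one, $U$, and the endomorphism ring
of $U(\kk)$ is $K_0(\kk) = \ZZ$.

A {\sf universal phantom} is a nonzero saturated category on which every additive invariant vanishes, cf.~\cite{GO}.
If $\CP$ is a universal phantom and $\CA$ is nonzero and saturated, then $\CA \otimes \CP$ is a universal phantom,
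because $U(\CA \otimes -)$ is an additive invariant.

\begin{lemma}\label{maxlength}
Suppose that a saturated category $\CD$ has a full exceptional collection of length $m$. If $\CP$ is the left or right orthogonal
of an exceptional collection of length $m$ in $\CD$ and $\CP \ne 0$, then $\CP$ and $\CP^\opp$ are universal phantoms.
\end{lemma}
\begin{proof}
We have $U(\CD) \cong U(\kk)^m$, so the summand $U(\CP)$ is the image of an idempotent integer matrix of size $m$.
The image of this matrix on $K_0(\CD) = \ZZ^m$ is $K_0(\CP)$, which has rank zero. Hence the matrix is zero.
The same argument applies to $\CD^\opp$.
\end{proof}

The only existence result for phantoms that we take from the literature is the following. It is part of the case $m = 0$ of the main theorem of~\cite{LS}.

\begin{theorem}[Liu--Shen]\label{ls}
There is an algebra $A$, given by the quiver $1 \to 2 \to 3$ with four arrows from $1$ to $2$, five arrows from $2$ to $3$,
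and seven linearly independent quadratic relations with integer coefficients, and there is an exceptional triple in $\Perf(A)$,
whose orthogonal $\CP_0$ is nonzero and satisfies $\HH^0(\CP_0) = \kk$ and $\HH^t(\CP_0) = 0$ for $t < 0$.
\end{theorem}

By Lemma~\ref{maxlength} both $\CP_0$ and $\CP_0^\opp$ are universal phantoms. We write
\begin{equation}\label{defh}
\HH^\bullet(\CP_0) = \kk \oplus H,
\end{equation}
so that $H$ is a finite dimensional graded vector space concentrated in degrees $\ge 1$.

\section{Star algebras}

The algebra of Theorem~\ref{ls} has nontrivial deformations. In this section we embed its derived category into that of an algebra which has no
Hochschild cohomology besides the scalars.

\subsection{Definition and Hochschild cohomology}

Let $\Gamma$ be a finite quiver without paths of length three, let $R$ be a subbimodule of the span of the paths of length two,
and let $\Lambda = \kk\Gamma/(R)$. The diagonal bimodule has the usual projective resolution
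\begin{equation}\label{res}
0 \to \Lambda \otimes R \otimes \Lambda \to \Lambda \otimes \kk\Gamma_1 \otimes \Lambda \to \Lambda \otimes \Lambda \to \Lambda \to 0,
\end{equation}
with tensor products over $\kk\Gamma_0$. Hence $\Lambda$ has global dimension at most $2$. For a finite dimensional module $M$ with
dimension vector $(m_v)$ we get
\begin{equation}\label{euler}
\chi_\Lambda(M,M) = \sum_{\text{vertices } v} m_v^2 \ - \sum_{\text{arrows } v \to v'} m_vm_{v'} \ + \sum_{\text{relations } v \to v'} m_vm_{v'},
\end{equation}
where the last sum runs over a basis of $R$.

\begin{definition}
A {\sf star algebra} is given by a quiver with one central vertex, finitely many {\sf sources}, each with a single arrow to the center,
and finitely many {\sf sinks}, each with a single arrow from the center. Some pairs of a source and a sink are declared {\sf incident}.
The relations say that the path joining an incident pair is zero.
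\end{definition}

We name sources and sinks after their arrows. Thus a module is a vector space $V$ with some maps $x$ into $V$ and some maps $y$ out of $V$,
such that $yx = 0$ for all incident pairs.

\begin{lemma}\label{starhh}
A star algebra $T$ is smooth and proper, $\Perf(T)$ has a full exceptional collection, and $\HH^\bullet(T) = \kk$.
\end{lemma}
\begin{proof}
Smoothness follows from~\eqref{res}, and the indecomposable projectives form a full exceptional collection.
Apply $\Hom(-,T)$ to~\eqref{res}. The term of degree $2$ vanishes, since the only path joining an incident pair is zero in $T$.
What remains is the cochain complex $\kk^{\Gamma_0} \to \kk^{\Gamma_1}$ of a tree.
\end{proof}

\subsection{Constructible vectors}

Let $L = \QQ^d$ with $d \ge 3$, let $e_1,\dots,e_d$ be its basis, and put $u = e_1 + \dots + e_d$. We define {\sf constructible}
vectors and covectors, up to nonzero scalars, by induction. The basis vectors, the dual basis covectors and $u$ are constructible.
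A nonzero vector annihilated by $d-1$ linearly independent constructible covectors is constructible, and so is a nonzero covector
annihilating $d-1$ linearly independent constructible vectors. The next lemma is classical.

\begin{lemma}\label{staudt}
Every nonzero vector of $L$ is constructible.
\end{lemma}
\begin{proof}
Call a subspace good if it is spanned by constructible vectors. Any independent set of constructible vectors can be completed
to a basis by some of the $e_i$, and the dual basis is then constructible. The same holds for covectors. So the good subspaces are exactly
the common kernels of sets of constructible covectors. In particular, they are closed under both sums and intersections.

Let $i,j,k$ be distinct. Intersecting $\langle e_i,e_j\rangle$ with the span of $u$ and the remaining basis vectors, we obtain $e_i + e_j$.
Intersecting it with $\langle e_i + e_k, e_j + e_k \rangle$, we obtain $e_i - e_j$. If $e_i + \lambda e_j$ is constructible, then so is the generator of
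\begin{equation*}
\langle e_i + \lambda e_j,\ e_k \pm e_j \rangle \cap \langle e_i + e_k,\ e_j \rangle = \langle e_i + (\lambda \pm 1)e_j + e_k \rangle.
\end{equation*}
Adding the line $\langle e_k\rangle$ and intersecting with $\langle e_i,e_j \rangle$, we obtain $e_i + (\lambda \pm 1)e_j$.
Thus $e_i + \lambda e_j$ is constructible for all $\lambda \in \ZZ$. For nonzero integers $p,q$ the vector $pe_i + qe_j$ spans
$\langle e_k + pe_i, e_k - qe_j\rangle \cap \langle e_i,e_j \rangle$, so all nonzero vectors with at most two nonzero coordinates are constructible.
Finally, let $v = \sum v_je_j$ with $v_i \ne 0$. The line $\langle v\rangle$ is the intersection, over all $j \ne i$, of the good hyperplanes spanned by
$v_ie_i + v_je_j$ and the $e_k$ with $k \ne i,j$.
\end{proof}

\subsection{The embedding}

\begin{proposition}\label{embed}
Let $A$ be given by the quiver $1 \to 2 \to 3$ with arrows $a_1,\dots,a_s$ from $1$ to $2$, arrows $b_1,\dots,b_t$ from $2$ to $3$,
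and linearly independent relations
\begin{equation*}
\rho_l = \sum_{i,j} c^l_{ji}\, b_ja_i,
\qquad c^l_{ji} \in \QQ,\quad 1 \le l \le r,
\end{equation*}
where $r \ge 1$ and $rs + t \ge 3$. Then there are a star algebra $T$ and a fully faithful DG-functor $\Perf(A) \to \Perf(T)$.
\end{proposition}
\begin{proof}
Let $L$ be the $\QQ$-vector space of dimension $d = rs + t$ with basis $e_{li}$, $f_j$, where $1 \le l \le r$, $1 \le i \le s$, $1 \le j \le t$.
Define a surjection $\beta$ from $L$ onto the $\QQ$-span of the arrows $b_j$, and covectors $\varphi_1,\dots,\varphi_s$, by
\begin{equation*}
\beta(e_{li}) = \sum_j c^l_{ji}b_j,
\qquad
\beta(f_j) = b_j,
\qquad
\varphi_i(e_{li'}) = \delta_{ii'},
\qquad
\varphi_i(f_j) = 0.
\end{equation*}
For a finite dimensional $A$-module $M = (M_1,M_2,M_3)$ put
\begin{equation*}
V(M) = M_1 \oplus (L \otimes_\QQ M_2) \oplus M_3.
\end{equation*}
Let $x^1,x^3$ be the inclusions of the outer summands and $y^1,y^3$ the projections onto them. A vector $v \in L$ gives a map
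$x_v : M_2 \to V(M)$, $m \mapsto v \otimes m$. A covector $\varphi$ gives a map $y_\varphi : V(M) \to M_2$, equal to $\varphi \otimes \mathrm{id}$
on the middle summand and to zero on the others. The module structure enters through the maps
\begin{equation}\label{maps}
\begin{aligned}
z_i &: V(M) \to M_2, &\qquad& z_i = y_{\varphi_i} - a_iy^1,\\
\eta &: V(M) \to M_3, && \eta(m, v \otimes m', m'') = \beta(v)m' + m'',\\
w_l &: M_1 \to V(M), && w_l = x^1 + \textstyle\sum_i x_{e_{li}}a_i.
\end{aligned}
\end{equation}
They satisfy $z_iw_l = 0$ and $\eta w_l = \rho_l = 0$.

We now list the sources and sinks of $T$. For each of them we name the earlier vertices incident to it; no other incidences are imposed.
In each step we also single out some {\em test maps}, which make sense for any $T$-module.
\begin{enumerate}
\item The sources $x^1$, $x^3$, and $x_v$ for $v$ in the basis of $L$. The test map is the sum of these $d+2$ maps into the central space.
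\item The sinks $y^1$, $y^3$, and $y_\varphi$ for $\varphi$ in the dual basis. Each is incident to all sources of step (1) except the corresponding one.
The test map is its composition with the corresponding source.
\item The source $x_u$, where $u$ is the sum of the basis vectors, incident to $y^1$ and $y^3$. The test maps are the $y_\varphi x_u$ for $\varphi$ in the dual basis.
\item Further sources $x_v$ and sinks $y_\varphi$, following a construction from Lemma~\ref{staudt}, until we have bases of $\Ker\beta$ and of each $\Ker\varphi_i$
among the vectors $v$. A new $x_v$ is incident to $y^1$, $y^3$ and to the $d-1$ sinks $y_\varphi$ used to construct $v$. Its test map is $y_\psi x_v$
for one dual basis covector $\psi$ with $\psi(v) \ne 0$. Dually, a new $y_\varphi$ is incident to $x^1$, $x^3$ and to the $d-1$ sources used
to construct $\varphi$. Its test map is $y_\varphi x_e$ for one basis vector $e$ with $\varphi(e) \ne 0$.
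\item The sinks $z_i$, incident to $x^3$ and to the $d-1$ sources $x_v$ with $v$ in the chosen basis of $\Ker\varphi_i$. The test map is $z_ix_{e_{1i}}$.
\item The sink $\eta$, incident to $x^1$ and to the $d-t$ sources $x_v$ with $v$ in the chosen basis of $\Ker\beta$. The test map is $\eta x^3$.
\item The sources $w_l$, incident to $y^3$, to $z_1,\dots,z_s$, to $\eta$, and to the $d-s$ sinks $y_\varphi$ of step (2) for which $\varphi$
vanishes on $e_{l1},\dots,e_{ls}$. The test map is $y^1w_l$.
\end{enumerate}
The maps defined above make $V(M)$ the central space of a $T$-module $F(M)$, and $F$ is an exact functor. Let $\CW$ be the full
subcategory of finite dimensional $T$-modules for which all test maps are isomorphisms. Then $F$ takes values in $\CW$,
and $\CW$ is closed under extensions by the five lemma.

We claim that $F$ is an equivalence onto $\CW$. Take a module in $\CW$ with central space $V$, and let $M_1,M_2,M_3$ be its spaces at
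the sources $x^1,x_u,x^3$. Step (1) decomposes $V$ into $d+2$ summands. Step (2) identifies the corresponding sinks with these summands
and their arrows with the projections. Step (3) identifies each of the $d$ middle summands with $M_2$. So
$V = M_1 \oplus (L \otimes M_2) \oplus M_3$, and all arrows introduced so far have the standard form.

In step (4) we argue by induction. The incidences force a new arrow $x_v$ to take values in $v \otimes M_2$, and the test map shows that it
is an isomorphism onto this subspace. So its source has a unique identification with $M_2$ for which $x_v$ is standard.
The argument for a new $y_\varphi$ is dual.

In step (5) the arrow $z_i$ factors through $M_1 \oplus ((L/\Ker\varphi_i) \otimes M_2)$ and is an isomorphism on the second summand.
This identifies its target with $M_2$, and $z_i$ takes the form~\eqref{maps} for a unique linear map $a_i : M_1 \to M_2$.
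In the same way step (6) identifies the target of $\eta$ with $M_3$, and $\eta$ takes the form~\eqref{maps} for unique linear maps $b_j : M_2 \to M_3$.
In step (7) the test map identifies the source of $w_l$ with $M_1$. The incidences with $y^3$ and the $y_\varphi$ give $w_l = x^1 + \sum_i x_{e_{li}}\xi_i$ for some maps $\xi_i$.
The incidences with the $z_i$ give $\xi_i = a_i$, and the incidence with $\eta$ says that $\rho_l = 0$.
Thus $M$ is an $A$-module and our $T$-module is isomorphic to $F(M)$. Every identification was made from the structure maps and the inverses of test maps, so it is
compatible with morphisms in $\CW$. We have therefore constructed a quasiinverse of $F$.

Next we compute $\chi_T(F(M),F(M))$ from~\eqref{euler}. Put $m_i = \dim M_i$ and $D = m_1 + dm_2 + m_3$. The center contributes $D^2$.
A source or sink carrying a space of dimension $m$ contributes $m(m - D + \sigma)$, where $\sigma$ is the sum of the dimensions at the earlier vertices incident to it.
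The contributions are as follows:
\begin{equation*}
\begin{array}{ll}
\text{the center and step (1):} & m_1^2 + dm_2^2 + m_3^2,\\
\text{steps (2) and (4):} & 0,\\
\text{step (3):} & m_2(m_2 - D + m_1 + m_3) = -(d-1)m_2^2,\\
\text{step (5):} & sm_2(m_2 - D + m_3 + (d-1)m_2) = -sm_1m_2,\\
\text{step (6):} & m_3(m_3 - D + m_1 + (d-t)m_2) = -tm_2m_3,\\
\text{step (7):} & rm_1(m_1 - D + dm_2 + 2m_3) = rm_1m_3.
\end{array}
\end{equation*}
Their sum is $\chi_A(M,M)$.

Now take $M = A$. We have $\Hom_T(F(A),F(A)) = \Hom_A(A,A)$. A self-extension of $F(A)$ lies in $\CW$, so it is the image under $F$ of a
sequence of $A$-modules. That sequence is exact, because $M_1,M_2,M_3$ occur among the spaces of $F(M)$, and hence it splits. So $\Ext^1_T(F(A),F(A)) = 0$.
The groups $\Ext^{>2}_T$ vanish, and the equality of Euler characteristics gives $\Ext^2_T(F(A),F(A)) = 0$.
Therefore the derived tensor product with the $T$-$A$-bimodule $F(A)$ induces a quasiisomorphism on the endomorphisms of the generator $A$.
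It follows that it is fully faithful on $\Perf(A)$.
\end{proof}

\section{Height of an exceptional object}

\subsection{Normal Hochschild cohomology}

Let $E$ be an exceptional object of a saturated category $\CD$, so that $\CD = \langle E^\perp, E \rangle$. In this case Kuznetsov's
{\sf normal Hochschild cohomology}~\cite{Ku} is
\begin{equation*}
\NHH^\bullet(E,\CD) = \Ext^\bullet(S(E),E),
\end{equation*}
and the {\sf height} of $E$ is the lowest degree in which it is nonzero. The next proposition is the case of a single object in
\cite[Theorem~3.3]{Ku}. That theorem is stated for varieties, so we include a proof in the generality we need.

\begin{proposition}\label{triangle}
There is a distinguished triangle $\RHom(S(E),E) \to \HC^\bullet(\CD) \to \HC^\bullet(E^\perp)$, where the second arrow is the restriction.
\end{proposition}
\begin{proof}
By Serre duality $\RHom(E,S(E)) = \kk$. Complete a nonzero morphism to a triangle $G \to E \to S(E)$. Then $G \in E^\perp$.
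For $F \in E^\perp$ we have $\RHom(F,S(E)) = 0$, hence $\RHom(F,G) \cong \RHom(F,E)$. Thus $\CD \cong E^\perp[G]$.
By~\eqref{happel} the fiber of the restriction is the fiber of the unit map $\kk \to \RHom(G,G)$. This map is identified with
$\RHom(E,E) \to \RHom(G,E)$, whose fiber is $\RHom(S(E),E)$.
\end{proof}

\begin{corollary}\label{split}
If $\HH^\bullet(\CD) = \kk$ and $E^\perp \ne 0$, then $\HH^\bullet(E^\perp) \cong \kk \oplus \NHH^\bullet(E,\CD)[1]$.
\end{corollary}
\begin{proof}
The restriction takes the unit to the unit, so it is injective. Now use the long exact sequence of the triangle.
\end{proof}

\begin{lemma}\label{mult}
For exceptional objects $E \in \CD$ and $E' \in \CD'$ we have
\begin{equation*}
\NHH^\bullet(E \boxtimes E',\CD \otimes \CD') \cong \NHH^\bullet(E,\CD) \otimes \NHH^\bullet(E',\CD').
\end{equation*}
In particular, the height is additive under tensor products.
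\end{lemma}
\begin{proof}
Combine~\eqref{serre} with the K\"unneth formula.
\end{proof}

\subsection{A fake point}

Tensor powers raise the height. To profit from this we need an ambient category whose own Hochschild cohomology does not grow
under tensor powers, and in which the orthogonal of a single exceptional object is a phantom.

\begin{lemma}\label{faithful}
There are a universal phantom $\CQ$ with $\HH^\bullet(\CQ) \cong \kk \oplus H$ and an object $G \in \CQ$ such that the evaluation map
$\HH^\bullet(\CQ) \to \Ext^\bullet(G,G)$ is an isomorphism. Moreover, $\CQ$ is admissible in a saturated category with a full exceptional collection.
\end{lemma}
\begin{proof}
Write $\CP_0 = \Perf(B)$. Applying Proposition~\ref{embed} to the algebra of Theorem~\ref{ls}, we get a star algebra $T$ and fully faithful DG-functors
\begin{equation*}
\Perf(B) \to \Perf(A) \to \Perf(T).
\end{equation*}
The composition is the tensor product with a $T$-$B$-bimodule $G$, and full faithfulness means that $B^\opp \to \RHom_T(G,G)$ is a quasiisomorphism. Put
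\begin{equation*}
\CQ = \Perf(T \otimes B^\opp) = \Perf(T) \otimes \CP_0^\opp.
\end{equation*}
This is a universal phantom, since $\CP_0^\opp$ is one. It is admissible in $\Perf(T \otimes A^\opp)$, which has a full exceptional collection.
The bimodule $G$ has finite dimensional cohomology, so $G \in \CQ$. By adjunction
\begin{equation*}
\Ext^\bullet_{T \otimes B^\opp}(G,G) \cong \HH^\bullet(B^\opp,\RHom_T(G,G)) \cong \HH^\bullet(B^\opp).
\end{equation*}
Read from right to left, this isomorphism lets a self-extension of the diagonal bimodule $B$ act on $G = G \otimes_B B$. In other words, it is the composition
\begin{equation*}
\HH^\bullet(B^\opp) \xrightarrow{\ \xi \mapsto 1 \otimes \xi\ } \HH^\bullet(\CQ) \longrightarrow \Ext^\bullet(G,G).
\end{equation*}
The first arrow is an isomorphism by Lemmas~\ref{kunneth} and~\ref{starhh}, hence so is the second.
It remains to note that $\HH^\bullet(B^\opp) \cong \HH^\bullet(B) = \kk \oplus H$ by~\eqref{defh}.
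\end{proof}

\begin{theorem}\label{fake}
There are a saturated category $\CC$ and an exceptional object $E \in \CC$ such that $E^\perp$ is a universal phantom and
\begin{equation*}
\HH^\bullet(\CC) = \kk,
\qquad
\NHH^\bullet(E,\CC) \cong H[-1].
\end{equation*}
In particular, $\CC$ has the additive invariants and the Hochschild cohomology of $\Perf(\kk)$ but is not equivalent to it,
and the height of $E$ is at least $2$. The category $\CC$ is admissible in a saturated category with a full exceptional collection.
\end{theorem}
\begin{proof}
Let $\CC = \CQ[G] = \langle \CQ,E \rangle$ with $\CQ$ and $G$ as in Lemma~\ref{faithful}. In the triangle~\eqref{happel} the summand $\HC^\bullet(\CQ)$
maps quasiisomorphically to $\RHom(G,G)$, so $\HH^\bullet(\CC) = \kk$. Corollary~\ref{split} gives $\kk \oplus H \cong \kk \oplus \NHH^\bullet(E,\CC)[1]$,
which is the second formula. The category $\CC$ has a nontrivial semiorthogonal decomposition, so it is not equivalent to $\Perf(\kk)$.
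Finally, if $\CQ$ is admissible in a category $\CD$ with a full exceptional collection, then $\CC$ is admissible in $\CD[G]$, which also has one.
\end{proof}

\subsection{Rigid phantoms}

Let $\CP_n$ be the right orthogonal of the exceptional object $E^{\boxtimes n}$ in $\CC^{\otimes n}$.

\begin{theorem}\label{main}
For every $n \ge 1$ the category $\CP_n$ is a universal phantom, admissible in the derived category of a smooth projective rational variety, and
\begin{equation*}
\HH^\bullet(\CP_n) \cong \kk \oplus H^{\otimes n}[1-n].
\end{equation*}
In particular, $\HH^0(\CP_n) = \kk$ and $\HH^t(\CP_n) = 0$ for all $t \le 2n-2$, $t \ne 0$.
\end{theorem}
\begin{proof}
The decomposition $\CC = \langle \CQ,E\rangle$ induces a semiorthogonal decomposition of $\CC^{\otimes n}$ whose components are indexed by
the subsets $I \subset \{1,\dots,n\}$ and are equivalent to $\CQ^{\otimes |I|}$. The component with $I = \varnothing$ comes last and is generated by $E^{\boxtimes n}$.
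The others are universal phantoms, and they form a semiorthogonal decomposition of $\CP_n$. So $\CP_n$ is a universal phantom.
By Theorem~\ref{fake} it is admissible in a saturated category with a full exceptional collection. By Orlov's theorem it is then admissible
in the derived category of an iterated projective bundle over $\kk$.

Lemma~\ref{kunneth} gives $\HH^\bullet(\CC^{\otimes n}) = \kk$, and Lemma~\ref{mult} gives
$\NHH^\bullet(E^{\boxtimes n},\CC^{\otimes n}) \cong H^{\otimes n}[-n]$. The formula now follows from Corollary~\ref{split}.
Since $H$ lives in degrees $\ge 1$, the space $H^{\otimes n}[1-n]$ lives in degrees $\ge 2n-1$.
\end{proof}

\begin{corollary}
For $n \ge 2$ the phantom $\CP_n$ is rigid and $\HH^1(\CP_n) = 0$. For $n \ge 3$ its obstruction space $\HH^3(\CP_n)$ vanishes too.
\end{corollary}

\section{Formal deformation spaces of phantoms}

The tensor product with $\CP_n$ kills all additive invariants of a category and leaves its Hochschild cohomology unchanged in low degrees.

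\begin{theorem}\label{universal}
Let $\CA$ be a nonzero saturated category and $N$ an integer. There are a universal phantom $\CP$ and a morphism of Gerstenhaber algebras
$\HH^\bullet(\CA) \to \HH^\bullet(\CP)$ which is injective in all degrees and bijective in degrees $\le N$. Moreover, $\Def_\CP \cong \Def_\CA$.
If $\CA$ is admissible in $\BD^b(X)$ for a smooth projective variety $X$, then $\CP$ is admissible in $\BD^b(X \times Y)$ for a smooth projective rational variety $Y$.
\end{theorem}
\begin{proof}
We may assume that $N \ge 3$. The space $\HH^\bullet(\CA)$ is finite dimensional, so it vanishes in degrees $< -m$ for some $m \ge 0$.
Choose $n$ with $2n - 1 - m > N$ and put $\CP = \CA \otimes \CP_n$. This is a universal phantom. By Lemma~\ref{kunneth} and Theorem~\ref{main}
\begin{equation*}
\HH^\bullet(\CP) \cong \HH^\bullet(\CA) \oplus \big(\HH^\bullet(\CA) \otimes H^{\otimes n}[1-n]\big),
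\end{equation*}
and the second summand lives in degrees $> N$. The inclusion of the first summand preserves products and is induced by a morphism of DG Lie algebras
$\HC^\bullet(\CA)[1] \to \HC^\bullet(\CP)[1]$. A morphism of DG Lie algebras which is surjective on $H^0$, bijective on $H^1$ and injective on $H^2$
induces an isomorphism of deformation functors~\cite{Ma}. These conditions hold because $N \ge 3$.
For the last claim take $Y$ such that $\CP_n$ is admissible in $\BD^b(Y)$.
\end{proof}

\begin{corollary}
The formal deformation spaces of phantoms are exactly the formal deformation spaces of nonzero saturated categories.
\end{corollary}

If we use the fake point itself in place of $\CP_n$, no bound on the degree is needed. So Hochschild cohomology cannot supplement
additive invariants to give a test for an admissible subcategory to be the whole category.

\begin{corollary}
Every nonzero saturated category $\CA$ is a proper admissible subcategory of a saturated category $\CA'$ such that the embedding induces
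an isomorphism on all additive invariants and $\HH^\bullet(\CA') \cong \HH^\bullet(\CA)$ as Gerstenhaber algebras.
\end{corollary}
\begin{proof}
Take $\CA' = \CA \otimes \CC = \langle \CA \otimes \CQ, \CA \boxtimes E \rangle$ and apply Lemma~\ref{kunneth} and Theorem~\ref{fake}.
\end{proof}

\section{The necessity of a bound on the degree}

One cannot take $N = \infty$ in Theorem~\ref{universal}, already for $\CA = \Perf(\kk)$.

\begin{proposition}\label{chi}
If $\CP$ is a universal phantom, then $\sum_t (-1)^t \dim \HH^t(\CP) = 0$. In particular, $\HH^t(\CP) \ne 0$ for some odd $t$.
\end{proposition}
\begin{proof}
Write $\CP = \Perf(B)$. The sum is the value $\chi(B,B)$ of the Euler form on $K_0(B \otimes B^\opp)$, and this group is zero because
$\CP \otimes \CP^\opp$ is a universal phantom. The second claim follows since $\HH^0(\CP) \ne 0$.
\end{proof}

\begin{corollary}
The phantoms $\CP_n$, $n \ge 1$, are pairwise inequivalent. In particular, there are infinitely many rigid phantoms.
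\end{corollary}
\begin{proof}
By Proposition~\ref{chi} we have $H \ne 0$. Let $h \ge 1$ be its lowest degree. By Theorem~\ref{main} the lowest positive degree in which $\HH^\bullet(\CP_n)$
is nonzero equals $n(h+1) - 1$, and this number determines $n$.
\end{proof}

Our results do not classify the total Hochschild cohomology of phantoms. For instance, Proposition~\ref{chi} allows it to be the cohomology of an
odd dimensional sphere, and we do not know whether such a phantom exists.

\end{document}
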